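\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\a}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\De}{\Delta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\vn}[1]{|\!|\!|#1|\!|\!|}
\allowdisplaybreaks

\title{Hydrodynamic limit of the exclusion process\\ in a rough non-reversible environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We derive a singular nonlinear PDE from the exclusion process on a discrete torus of any dimension, driven by a static drift field of regularity $\a-1$ with $\a\ge 0.49$. This includes the regularity of one dimensional white noise. The field is not smoothed and need not be a gradient, so that the process is not reversible and its invariant measures are unknown. The limit is global in time, holds for arbitrary initial configurations with an algebraic rate, and depends on a second order enhancement of the field. For Sinai's environment and for crossing random layers, the limit equation needs no renormalization.
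\end{abstract}

\section{Introduction}

This paper obtains a singular PDE as the hydrodynamic limit of the exclusion process in a rough, non-reversible environment. Funaki, Hoshino, Sethuraman and Xie \cite{FHSX} found a controlled structure behind such PDEs in one dimension. We show that the same structure is present in the particle system, at all scales and in all dimensions.

\subsection{Exclusion process in a random drift field}

Let $\T^d=\R^d/\Z^d$ and $\Lambda_N=(N^{-1}\Z/\Z)^d$. We write $y^i=y+\be_i/N$ and call $e=(y,y^i)$ an edge in direction $i$. The exclusion process $\eta_t\in\{0,1\}^{\Lambda_N}$ has the generator
\begin{equation}\label{gen}
L_Nh(\eta)=N^2\sum_{x\sim y}p(x,y)\,\eta_x(1-\eta_y)\nabla_{xy}h(\eta),
\qquad \nabla_{xy}h(\eta)=h(\eta^{xy})-h(\eta).
\end{equation}
The sum is over ordered pairs of neighbors, and $\eta^{xy}$ is $\eta$ with the values at $x,y$ exchanged. We identify $\eta$ with the function equal to $\eta_y$ on the cell $C_y=y+[-\frac1{2N},\frac1{2N})^d$. If $p(y,y\pm\be_i/N)=1\pm b_i(y)/2N$ with a smooth field $b$, the hydrodynamic equation, which goes back to \cite{KOV}, is
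\begin{equation}\label{pde}
\partial_t\rho=\De\rho-\nabla\cdot\{\chi(\rho)b\},\qquad \chi(\rho)=\rho(1-\rho).
\end{equation}

Independent disorder produces much rougher fields. Let $\zeta^k(j)\in\R^d$, $1\le k\le d$, $j\in\Z/N\Z$, be i.i.d.\ bounded centered vectors with covariance $\Sigma$, and set
\begin{equation}\label{layer}
p(y,y\pm\be_i/N)=1\pm\frac1{2\sqrt N}\sum_{k=1}^d\zeta^k_i(Ny_k).
\end{equation}
Formally $b(x)=\sum_k\dot W^k(x_k)$, where the $W^k$ are independent $\R^d$-valued Brownian motions with covariance $\Sigma$.

For $d=1$, \eqref{layer} is Sinai's environment in the scaling of the Brox diffusion. Landim, Pacheco, Sethuraman and Xue \cite{LPSX} studied the zero-range process in it. They predicted a hydrodynamic equation with white noise drift, and proved the limit after averaging the environment over $\varepsilon N$ sites. The limit $\varepsilon\downarrow0$ was then taken at the level of the PDE $\partial_tv=\De\varphi(v)+\nabla\{\chi(v)\xi\}$, locally in time in \cite{FHSX} and globally for $\chi=\varphi$ in \cite{FX}. The tagged particle was treated in the same two steps in \cite{HLS}. Such two-step limits do not describe the particle system in the original environment.

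For $d\ge2$, \eqref{layer} superposes $d$ families of random layers of the type introduced in \cite{MdM}, and each axis also carries a Sinai potential. In general the drift is neither a gradient nor divergence free. The exclusion process is then not reversible and, unlike the zero-range process, has no known invariant measures. Earlier hydrodynamic limits in random environment use symmetric rates \cite{F}, reversibility \cite{FM}, \cite{Q}, product invariant measures \cite{BM}, or attractiveness in one dimension at the Euler scale \cite{BGRS}. Distributional drifts have been studied for a single diffusion \cite{CC}, for nonlinear Fokker--Planck equations with regularity above $-\frac12$ \cite{IR}, and for interacting diffusions \cite{BIR}.

The problem we solve is to derive \eqref{pde} directly from \eqref{gen} in a regime where the product $\chi(\rho)b$ has no classical meaning. We know of no earlier result of this kind.

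\subsection{Singular hydrodynamic equation}\label{sec:1.2}

If $b\in C^{\a-1}$, one expects $\rho\in C^\a$, and $\chi(\rho)b$ is ill-defined for $\a\le\frac12$. Two observations of \cite{FHSX} deal with this in one dimension. The solution is controlled by a primitive of the noise, with derivative proportional to $\chi/\varphi'$, and the resonant product of the noise with its primitive is a total derivative. To use them in any dimension, write $b=\nabla V+q$ with $\nabla\cdot q=0$, and set
\begin{equation}\label{P}
P(v,c)=\frac{ce^v}{1-c+ce^v},\quad c\in[0,1],\qquad\text{so that}\quad \partial_vP=\chi(P).
\end{equation}
The controlled ansatz is $\rho=P(V,\theta)$ with $\theta$ more regular than $V$. For a frozen value $\theta=c$, the flux $\chi(\rho)\nabla V$ is the total derivative $\nabla P(V,c)$. The only new datum is therefore a meaning for the product $Vq$.

Let $\a\in(\frac13,\frac12)$. A test function is a smooth $\phi$ supported in $[-1,1]^d$ with $\|\phi\|_{C^1}\le1$, and $\phi_x^\la=\la^{-d}\phi((\cdot-x)/\la)$. An \emph{enhanced field} is a triple $\hat b=(V,q,\V)$, where $V$ is a function and $q,\V$ are $\R^d$-valued distributions on $\T^d$, such that $\nabla\cdot q=0$ and
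\begin{equation}\label{enh}
\|V\|_{C^\a}\le M,\qquad|\langle q,\phi_x^\la\rangle|\le M\la^{\a-1},\qquad
|\langle\V-V(x)q,\phi_x^\la\rangle|\le M\la^{2\a-1}
\end{equation}
for all $x$, $\phi$ and $\la\in(0,1]$. The least such $M$ is $\|\hat b\|$. We write $\hat b^n\to\hat b$ if the norms are bounded, $V^n\to V$ uniformly, and $q^n\to q$, $\V^n\to\V$ as distributions.

On the lattice, we put $V_{xy}=V(y)-V(x)$ and assume the following.

\medskip\noindent
{\bf Condition (A).} There are a function $V$ and an antisymmetric matrix function $H$ on $\Lambda_N$, a vector $\bar q\in\R^d$ and numbers $\sigma_e$ such that, for all $e=(y,y^i)$,
\begin{equation}\label{A}
\begin{aligned}
p(y,y^i)&=\sigma_e e^{V_e/2}+\frac{q_e}{2N}+O(N^{-3\a}),&\quad \sigma_e&=1+O(N^{-\a}),\\
p(y^i,y)&=\sigma_e e^{-V_e/2}-\frac{q_e}{2N}+O(N^{-3\a}),&\quad
q_e&=\bar q_i+N\sum_l\{H_{il}(y)-H_{il}(y-\be_l/N)\}.
\end{aligned}
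\end{equation}
A constant $M$ bounds the constants in \eqref{A}, $|\bar q|$, the $\a$-H\"older norms of $V$ and $H$ on $\Lambda_N$, and $\|\hat b^N\|$.

\medskip
Here $\hat b^N=(V^N,q^N,\V^N)$ is the interpolated field. Namely, $V^N$ is the multilinear interpolation of $V$ and, with sums over the edges in direction $i$,
$$
q^N_i=\sum_eq_ew_e,\qquad \V^N_i=\sum_e\bar V_eq_ew_e,\qquad w_e(x)=N\int_0^{1/N}1_{C_y}(x-t\be_i)\,dt,
$$
where $\bar V_e=\frac12(V(y)+V(y^i))$. Note that $\sum_ew_e=1$ and
\begin{equation}\label{dw}
\partial_iw_e=N(1_{C_y}-1_{C_{y^i}}),
\end{equation}
which gives $\nabla\cdot q^N=0$.

\subsection{Main results and structure of the paper}

Fix $T>0$. Let $\mathcal K$ be the set of measurable $\rho:\T^d\to[0,1]$, with the metric given by $\|\rho\|_*=\sup\{\int\rho\phi\,dx:\ \|\phi\|_{C^1}\le1\}$. We first give a meaning to \eqref{pde}.

\begin{thm}\label{thm:pde}
Let $\a\in(\frac49,\frac12)$. There is a unique sequentially continuous map $(\hat b,\rho_0)\mapsto\rho[\hat b,\rho_0]\in C([0,T],\mathcal K)$, defined for all enhanced fields and all $\rho_0\in\mathcal K$, which for smooth $\hat b$ gives the classical solution of
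\begin{equation}\label{smooth}
\partial_t\rho=\De\rho-\nabla\cdot\big\{\chi(\rho)(\nabla V+q)+\chi(\rho)\chi'(\rho)(\V-Vq)\big\},\qquad\rho(0)=\rho_0.
\end{equation}
It preserves the order of initial values and contracts their $L^1$-distance.
\end{thm}

The hydrodynamic limit, which is our main result, reads as follows.

\begin{thm}\label{thm:main}
Let $d\ge1$, $\a\in[\frac{49}{100},\frac12)$ and assume {\rm(A)}. There is $C=C(d,M,T)$ such that, for every initial configuration $\eta_0$,
\begin{equation}\label{rate}
\sup_{t\le T}E\big\|\eta_t-\rho[\hat b^N,\eta_0](t)\big\|_*\le CN^{-1/100}.
\end{equation}
If {\rm(A)} holds for all large $N$ with the same $M$, $\hat b^N\to\hat b$, and $\eta_0\to\rho_0$ in probability in $\mathcal K$, then
\begin{equation}\label{hdl}
\lim_{N\to\infty}\sup_{t\le T}E\big\|\eta_t-\rho[\hat b,\rho_0](t)\big\|_*=0.
\end{equation}
\end{thm}

\begin{cor}\label{cor}
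The environments \eqref{layer} and the Brownian motions $W^k$ can be realized on one probability space so that \eqref{hdl} holds for almost every realization, with $\hat b$ the Stratonovich enhancement of $b=\sum_k\dot W^k(x_k)$. The limit $\rho$ is also the limit in probability of the classical solutions of \eqref{pde} with the $\dot W^k$ mollified, without any counterterm. For $d=1$ and $\rho_0\in C^\a$, it extends the local paracontrolled solution of \cite{FHSX}.
\end{cor}

\begin{rem}
{\rm(i)} The enhancement is visible in the particle system. Let $d=2$, $N\in4\Z$, $\sigma_e=1$, $V(y)=N^{-1/2}\cos(\pi Ny_1/2)$ and $q=(0,NV)$. Then {\rm(A)} holds and the drift tends to $0$. However $\V^N\to(0,\frac12)$, so the hydrodynamic equation is $\partial_t\rho=\De\rho-\frac12\partial_2\{\chi\chi'(\rho)\}$.\\
{\rm(ii)} The threshold $\frac{49}{100}$ is not optimized, and we do not reach the natural limit $\frac13$ of a first order expansion. Drifts which are independent from site to site in $d\ge2$ have regularity $-\frac d2$ and are not covered.
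\end{rem}

The entropy method \cite{GPV} only gives a bound of order $N^{2-4\a}$ on the normalized Dirichlet form. Since this diverges, the usual compactness argument is not available. We show instead that the microscopic current is almost additive along paths, in the sense of the sewing lemma \cite{G}. The resulting errors are small enough to be absorbed by a quantitative form of Kru\v zkov's $L^1$-estimate \cite{K}, written in the variable $\theta$.

Some ingredients have precedents. Entropies adapted to stationary states appear in \cite{AP}, and a variable like $\theta$ is used in \cite{FX}. Long jumps were used for disordered lattice gases in \cite{Q}, and dyadic block replacements in \cite{GJ}. The mollifiers are modelled on those of \cite{CMW}.

Section \ref{sec:2} replaces \eqref{pde} by a family of classical equations, one for each scale. In Section \ref{sec:3} we compare them with each other and with the particle system, and prove both theorems. The microscopic input, Proposition \ref{prop}, is proved in Section \ref{sec:4}. Section \ref{sec:5} treats the environment \eqref{layer} and proves Corollary \ref{cor}.

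\section{Reduction to coarse-grained equations}\label{sec:2}

In this section $\hat b$ is an enhanced field with $\|\hat b\|\le M$. The constants in $\lesssim$ and $O(\cdot)$ depend only on $d,\a,M,T$.

\subsection{Controlled product and mollifiers}

\begin{lem}\label{lem:rec}
For $F\in C^2([-M,M])$, put $\Pi_x=F(V(x))q+F'(V(x))(\V-V(x)q)$.\\
{\rm(i)} There is a distribution $F(V)\diamond q$, linear in $F$, such that
\begin{equation}\label{rec}
|\langle F(V)\diamond q-\Pi_x,\phi_x^\la\rangle|\lesssim\|F\|_{C^2}\la^{3\a-1}.
\end{equation}
No other distribution satisfies \eqref{rec}, with any constant.\\
{\rm(ii)} If $V$ is Lipschitz and $q,\V$ are bounded, then $F(V)\diamond q=F(V)q+F'(V)(\V-Vq)$.\\
{\rm(iii)} If $\hat b^n\to\hat b$, then $F(V^n)\diamond q^n\to F(V)\diamond q$ as distributions.
\end{lem}

\begin{proof}
We have
\begin{align*}
\Pi_x-\Pi_y={}&\{F(V(x))-F(V(y))-F'(V(y))(V(x)-V(y))\}\,q\\
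&+\{F'(V(x))-F'(V(y))\}(\V-V(x)q).
\end{align*}
The two coefficients are of order $|x-y|^{2\a}$ and $|x-y|^\a$. By \eqref{enh}, $\Pi_x$ is thus the germ of a modelled distribution of order $3\a-1>0$, and (i) is the reconstruction theorem, Theorem 3.10 of \cite{H}. The function in (ii) differs from $\Pi_x$ by a bounded multiple of $|\cdot-x|$, so it satisfies \eqref{rec}. The sequence in (iii) is bounded in $C^{\a-1}$, and each of its limit points satisfies \eqref{rec}.
\end{proof}

Scales $s,r$ are always small negative powers of $2$. Let $U_s$ be the uniform probability density on $[-\frac s2,\frac s2]^d$ and $\psi_s=U_s*U_{s/2}*U_{s/4}*\cdots$. Then $\psi_s=s^{-d}\psi_1(\cdot/s)$ is smooth, is supported in $[-s,s]^d$, and satisfies
\begin{equation}\label{semi}
\psi_{2s}=U_{2s}*\psi_s.
\end{equation}
For $c\in[0,1]$ define
$$
B(\cdot,c)=\chi(P(V,c))\diamond q,\qquad P_s=\psi_s*P(V,c),\qquad B_s=\psi_s*B,\qquad F_s=\nabla_xP_s+B_s.
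$$
These are smooth in $c$ by linearity in Lemma \ref{lem:rec}. We write $P_s'=\partial_cP_s$.

\subsection{Basic estimates}

\begin{lem}\label{lem:coef}
We have $P_s'\gtrsim1$ and, for $k=0,1,2$,
$$
|\partial_c^kP_s|\lesssim1,\qquad|\partial_c^k\nabla_xP_s|+|\partial_c^kB_s|+s|\nabla_xF_s|\lesssim s^{\a-1}.
$$
Moreover, $(B_s)_i=(Z_s)_i+\sum_l\partial_{x_l}(\mathsf H_s)_{il}$, where $\mathsf H_s$ is antisymmetric and
$$
|\partial_c^kZ_s|\lesssim s^{2\a-1},\qquad|\partial_c^k\mathsf H_s|\lesssim1.
$$
\end{lem}

\begin{proof}
The first bounds follow from $P(V,c)\in C^\a$ and $B\in C^{\a-1}$. Since $\nabla\cdot q=0$, we may subtract $\chi(P(V(x),c))q$ from $B$ when we test $\nabla\cdot B$ against $\phi_x^\la$. By \eqref{enh} and \eqref{rec}, the result is $O(\la^{2\a-2})$ if $\|\phi\|_{C^2}\le1$. Hence $\nabla\cdot B\in C^{2\a-2}$. In the Helmholtz decomposition of $B$ we therefore have
$$
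Z=\textstyle\int B+\nabla\De^{-1}\nabla\cdot B\in C^{2\a-1},\qquad\mathsf H_{il}=\De^{-1}(\partial_lB_i-\partial_iB_l)\in C^\a.
$$
Take $Z_s=\psi_s*Z$ and $\mathsf H_s=\psi_s*\mathsf H$. The derivatives in $c$ are treated in the same way.
\end{proof}

\subsection{Derivation of the coarse-grained equation}

Let $\Theta_s(x,\cdot):[0,1]\to[0,1]$ be the inverse of $P_s(x,\cdot)$. Mollifying \eqref{pde} with $\theta$ frozen leads to
\begin{equation}\label{Es}
\partial_t\rho_s=\cA_s(\rho_s):=\De\rho_s-\nabla\cdot\{F_s(x,\Theta_s(x,\rho_s))\},\qquad\rho_s(0)=\psi_s*\rho_0.
\end{equation}
The flux is smooth and vanishes at $\rho_s=0,1$. So \eqref{Es} has a unique global smooth solution, with values in $[0,1]$.

Let $\rho$ be smooth and $\theta=\Theta_s(x,\rho)$. Then $\nabla\rho-\nabla_xP_s=P_s'\nabla\theta$. By antisymmetry, $\sum_{i,l}\partial_i\partial_l\{(\mathsf H_s)_{il}(x,\theta(x))\}=0$. These two facts give
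\begin{equation}\label{div}
\cA_s(\rho)=\nabla\cdot\mathcal J,\qquad\mathcal J=(P_s'I+\partial_c\mathsf H_s)(x,\theta)\nabla\theta-Z_s(x,\theta).
\end{equation}
The matrix in \eqref{div} is bounded and uniformly elliptic. The gain is that the drift now has size $s^{2\a-1}$ instead of $s^{\a-1}$.

\begin{lem}\label{lem:en}
The function $\bar\theta=\Theta_s(x,\rho_s)$ satisfies $\int_0^T\|\nabla\bar\theta\|_{L^2}^2dt\lesssim s^{4\a-2}$ and $|\nabla\bar\theta|\lesssim s^{-1}$.
\end{lem}

\begin{proof}
By \eqref{div},
$$
\frac d{dt}\int\!\!\int_0^{\bar\theta}cP_s'(x,c)\,dc\,dx=-\int P_s'|\nabla\bar\theta|^2+\int Z_s\cdot\nabla\bar\theta,
$$
which gives the first bound. In the variables $(t/s^2,x/s)$, the flux and the initial value in \eqref{Es} are bounded in $C^1$, uniformly in $s$. The standard gradient estimate for bounded solutions gives $|\nabla\rho_s|\lesssim s^{-1}$, and hence the second bound.
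\end{proof}

\section{Stability of the coarse-grained equations}\label{sec:3}

\subsection{Formulation of the result and proof of Theorems \ref{thm:pde} and \ref{thm:main}}

Both theorems follow from the next one.

\begin{thm}\label{thm:3}
{\rm(i)} If $\a\in(\frac49,\frac12)$, then $\sup_{t\le T}\|\rho_s(t)-\rho_{2s}(t)\|_*\lesssim s^{\frac92\a-2}$.\\
{\rm(ii)} Assume {\rm(A)} with $\a=\frac{49}{100}$, and let $N^{-1/5}\le s<2N^{-1/5}$ with $N$ large. If $\rho_s$ solves \eqref{Es} for the field $\hat b^N$ and $\rho_0=\eta_0$, then
$$
\sup_{t\le T}E\|\psi_s*\eta_t-\rho_s(t)\|_{L^1}\lesssim N^{-1/100}.
$$
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:pde}]
By (i), $\rho[\hat b,\rho_0]=\lim_{s\to0}\rho_s$ exists in $C([0,T],\mathcal K)$, and
\begin{equation}\label{unif}
\sup_{t\le T}\|\rho_s(t)-\rho[\hat b,\rho_0](t)\|_*\lesssim s^{\frac92\a-2}.
\end{equation}
We use the following consequence of Duhamel's formula and Gronwall's lemma. Solutions of $\partial_t\rho=\De\rho-\nabla\cdot G(x,\rho)$ converge in $C([0,T],L^1)$ if the initial values converge in $L^1$ and the fluxes $G$ converge uniformly to a flux which is Lipschitz in $\rho$.

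For fixed $s$, this and Lemma \ref{lem:rec}-(iii) show that $\rho_s$ is continuous in $(\hat b,\rho_0)$. By \eqref{unif}, so is the limit. For smooth $\hat b$, Lemma \ref{lem:rec}-(ii) shows that the flux of \eqref{Es} tends uniformly to that of \eqref{smooth} as $s\to0$. So the limit is the classical solution.

For uniqueness, it suffices to show that the smooth fields $\psi_s*\hat b$ converge to $\hat b$. Only the last bound in \eqref{enh} needs a check. Replacing $\psi_s*V(x)$ by $V(x)$ costs $s^\a(\la\vee s)^{\a-1}$, and what remains is $O((\la\vee s)^{2\a-1})$, as required. Finally, order preservation and $L^1$-contraction hold for \eqref{Es} and pass to weak limits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Condition (A) for some $\a$ implies it for smaller ones, so we take $\a=\frac{49}{100}$. We may also take $N$ large. Then \eqref{rate} follows from Theorem \ref{thm:3}-(ii), \eqref{unif} and $\|\psi_s*\eta-\eta\|_*\lesssim s$. Conditioning on $\eta_0$ and using the continuity in Theorem \ref{thm:pde}, we get \eqref{hdl}.
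\end{proof}

\subsection{Stability estimate and estimates on the current}

Let $S(z)=S_1(z/\de)$, $\de\in(0,1]$, where $S_1$ is smooth, odd, nondecreasing and equal to $1$ on $[1,\infty)$. For a smooth $\rho:\T^d\to[0,1]$, put $\theta=\Theta_s(x,\rho)$, $z=\theta-\bar\theta$ and
$$
\Phi(t,\rho)=\int\!\!\int_{\bar\theta(t,x)}^{\theta(x)}S(c-\bar\theta(t,x))\,P_s'(x,c)\,dc\,dx .
$$
Then $0\le\|\rho-\rho_s(t)\|_{L^1}-\Phi\lesssim\de$ and $\Phi\ge0$. As a function of the value $\rho(x)$, the inner integral has first derivative $S(z)$ and second derivative $O(\de^{-1})$.

\begin{lem}\label{lem:stab}
There are $c_0\gtrsim1$ and a function $R\ge0$ with $\int_0^TR\,dt\lesssim s^{3\a-2}$, both independent of $\rho$, such that
$$
\partial_t\Phi(t,\rho)+\int S(z)\cA_s(\rho)\,dx\le-c_0\de\|\nabla S(z)\|_{L^2}^2+\de R(t).
$$
\end{lem}

\begin{proof}
We have $\partial_t\Phi=-\int(S(z)+\Gamma)\,\partial_t\rho_s\,dx$, where
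$$
\Gamma=\int_0^zS'(c)\Big\{\frac{P_s'(x,\bar\theta+c)}{P_s'(x,\bar\theta)}-1\Big\}dc.
$$
Only $|c|\le\de$ contributes. There the bracket and its derivative in $\bar\theta$ are $O(\de)$, and its gradient in $x$ is $O(\de s^{\a-1})$. With $m=|\nabla\bar\theta|+s^{2\a-1}$, it follows that
$$
|\nabla\Gamma|\lesssim\de S'(z)|\nabla z|+\de(m+s^{\a-1}).
$$
Let $\mathcal J,\bar{\mathcal J}$ be given by \eqref{div} for $\rho$ and $\rho_s$. Then $|\bar{\mathcal J}|\lesssim m$ and
$$
\mathcal J-\bar{\mathcal J}=(P_s'I+\partial_c\mathsf H_s)(x,\theta)\nabla z+O(|z|m).
$$
The left hand side in the lemma equals $-\int S'(z)\nabla z\cdot(\mathcal J-\bar{\mathcal J})+\int\nabla\Gamma\cdot\bar{\mathcal J}$. It is therefore at most
$$
-\int P_s'S'(z)|\nabla z|^2+C\de\int S'(z)|\nabla z|m+C\de\int(m+s^{\a-1})m .
$$
Apply Young's inequality to the middle term. Since $S'\lesssim\de^{-1}$, we obtain the claim with $R=C\int(m^2+s^{\a-1}m)dx$. The bound on $R$ follows from Lemma \ref{lem:en}.
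\end{proof}

We turn to the particle system, in the setting of Theorem \ref{thm:3}-(ii). Let $\nu$ be the product measure with $\nu(\eta_x=1)=P(V(x),\frac12)$. For a probability density $f$ with respect to $\nu$, let $E_f$ be the expectation under $f\nu$. Define $D_{xy}\ge0$ and $\D$ by
$$
D_{xy}^2=e^{V_{xy}/2}E_\nu\big[\eta_x(1-\eta_y)(\nabla_{xy}\sqrt f)^2\big],\qquad\D=\D(f)=N^{2-d}\sum_eD_e^2.
$$
Note that $D_{xy}=D_{yx}$. We write $\|h\|_f^2=E_f|h|^2$ and, for a field $Y(x,\eta)$, $\vn Y^2=\int\|Y(x)\|_f^2dx$.

Put $m_s(x,y)=\psi_s*1_{C_y}(x)$, $m_s(x,e)=\psi_s*w_e(x)$ and $\theta_s=\Theta_s(x,\psi_s*\eta)$. The current through $e=(y,y^i)$ and its average are
$$
j_e=p(y,y^i)\eta_y(1-\eta_{y^i})-p(y^i,y)\eta_{y^i}(1-\eta_y),\qquad J_i(x)=N\sum_em_s(x,e)j_e,
$$
where the sum is over the edges in direction $i$. By \eqref{dw}, $L_N(\psi_s*\eta)=-\nabla\cdot J$. In other words,
\begin{equation}\label{Leta}
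L_N(\psi_s*\eta)=\cA_s(\psi_s*\eta)-\nabla\cdot\cE,\qquad\cE=J+\nabla\psi_s*\eta-F_s(x,\theta_s).
\end{equation}
The following estimates are proved in Section \ref{sec:4}.

\begin{prop}\label{prop}
{\rm(i)} The density $f_t$ of $\eta_t$ satisfies $\int_0^T\D(f_t)dt\lesssim N^{2-4\a}$.\\
{\rm(ii)} Let $h(x,\eta)\in\R^d$ satisfy $|\nabla_eh|\le\ell/N$ for all $x,\eta$ and all edges $e$. Then, for every density $f$,
\begin{equation}\label{negl}
\Big|E_f\int h\cdot\cE\,dx\Big|\lesssim N^{-9/100}(1+\D^{1/2})\vn h+\ell .
\end{equation}
\end{prop}

\subsection{Proof of Theorem \ref{thm:3}}

(i) Let $\rho=U_{2s}*\rho_s$ and $\theta=\Theta_{2s}(x,\rho)$. By \eqref{semi}, $\rho(0)=\rho_{2s}(0)$ and $\partial_t\rho=\cA_{2s}(\rho)+\nabla\cdot\cE'$, where
$$
\cE'(x)=\int U_{2s}(x-y)\{F_s(y,\theta(x))-F_s(y,\bar\theta(y))\}dy,\qquad\bar\theta=\Theta_s(\cdot,\rho_s).
$$
The same integral with $P_s$ in place of $F_s$ vanishes. Since $P_s'\asymp1$, this gives
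$$
|\theta(x)-U_{2s}*\bar\theta(x)|\lesssim\int U_{2s}(x-y)|\bar\theta(y)-U_{2s}*\bar\theta(x)|\,dy.
$$
By Lemma \ref{lem:coef} and Poincar\'e's inequality, $\|\cE'\|_{L^2}\lesssim s^\a\|\nabla\bar\theta\|_{L^2}$. Hence $\int_0^T\|\cE'\|_{L^2}^2dt\lesssim s^{6\a-2}$. Lemma \ref{lem:stab} at scale $2s$ yields $\frac d{dt}\Phi(t,\rho(t))\lesssim\de R+\de^{-1}\|\cE'\|_{L^2}^2$, and so
$$
\sup_{t\le T}\|\rho(t)-\rho_{2s}(t)\|_{L^1}\lesssim\de s^{3\a-2}+\de^{-1}s^{6\a-2}.
$$
Take $\de=s^{3\a/2}$ and use $\|\rho-\rho_s\|_*\lesssim s$.

(ii) Let $\de=N^{-1/8}$ and $h=\nabla S(\theta_s-\bar\theta)$. A jump across an edge changes $\psi_s*\eta$ by $O((Ns)^{-d-1})$, on a set of volume $O(s^d)$. It changes the gradients of $\psi_s*\eta$ and $\theta_s$ by $O(s^{-1}(Ns)^{-d-1})$. Also $|\nabla\theta_s|+|\nabla\bar\theta|\lesssim s^{-1}$. Therefore $|\nabla_eh|\le\ell/N$ with
$$
\ell=C\de^{-2}s^{-2}(Ns)^{-d}\lesssim N^{-3/20}.
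$$
By Taylor's formula and \eqref{Leta},
$$
L_N\Phi(t,\psi_s*\eta)=\int S(z)\cA_s(\psi_s*\eta)+\int h\cdot\cE+O\big(\de^{-1}N^{2+d}s^d(Ns)^{-2d-2}\big),
$$
and the last term is $O(\ell)$. Lemma \ref{lem:stab} and \eqref{negl} now give
\begin{align*}
\frac d{dt}E\,\Phi(t,\psi_s*\eta_t)&\le-c_0\de\vn h^2+\de R+CN^{-9/100}(1+\D(f_t)^{1/2})\vn h+C\ell\\
&\lesssim\de R+\de^{-1}N^{-18/100}(1+\D(f_t))+\ell .
\end{align*}
We have $\Phi=0$ at $t=0$. By Proposition \ref{prop}-(i), the time integrals of the three terms are bounded by constants times
$$
N^{-0.125+0.106},\qquad N^{0.125-0.18+0.04},\qquad N^{-0.15}.
$$
Each of these, and also $\de$, is at most $N^{-1/100}$. \qed

\section{Proof of Proposition \ref{prop}}\label{sec:4}

We assume (A) with $\a=\frac{49}{100}$ and $N$ large, so that $\frac12\le p\le2$. Put $q_*=\max_e|q_e|$. Then $q_*\lesssim N^{1-\a}$, and $q_*\lesssim1$ if $d=1$.

For any two sites $x,y$ and any function $h(\eta)$, set
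$$
u_{xy}=e^{V_{xy}/2}\eta_x(1-\eta_y)-e^{-V_{xy}/2}\eta_y(1-\eta_x),\qquad[h]_{xy}=D_{xy}\|h\|_f+\|\nabla_{xy}h\|_\infty.
$$
Thus $u_{xy}=-u_{yx}$ is the current of a long jump which is reversible for $\nu$. The first lemma says that it is almost additive along paths.

\begin{lem}\label{lem:sew}
{\rm(i)} For all functions $g,h$,
\begin{align}
E_f[hu_{xy}]&=-e^{V_{xy}/2}E_\nu[\eta_x(1-\eta_y)\nabla_{xy}(hf)],\label{ibp}\\
|E_f[ghu_{xy}]|&\lesssim\|g\|_\infty[h]_{xy}+\|\nabla_{xy}g\|_\infty\|h\|_f.\label{ibp2}
\end{align}
{\rm(ii)} If $\gamma$ is a path of $n\le4dN$ oriented edges from $x$ to $y$, then
$$
D_{xy}\lesssim\sum_{e\in\gamma}D_e,\qquad\|\nabla_{xy}h\|_\infty\le2\sum_{e\in\gamma}\|\nabla_eh\|_\infty.
$$
{\rm(iii)} For such a path, possibly closed,
$$
\Big|E_f\Big[h\Big(\sum_{e\in\gamma}u_e-u_{xy}\Big)\Big]\Big|\lesssim\Big(\frac nN\Big)^\a\sum_{e\in\gamma}[h]_e.
$$
\end{lem}

\begin{proof}
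(i) If $\eta_x=1$ and $\eta_y=0$, then $\nu(\eta^{xy})=e^{V_{xy}}\nu(\eta)$. This gives \eqref{ibp}. Let a prime denote evaluation at $\eta^{xy}$. For $G=gh$,
$$
\nabla_{xy}(Gf)=(G\sqrt f+G'\sqrt{f'})\nabla_{xy}\sqrt f+(g'\nabla_{xy}h+h\nabla_{xy}g)\sqrt{ff'},
$$
and \eqref{ibp2} follows from Schwarz's inequality.

(ii) Let $x,y,z$ be distinct and let $\omega$ be the oscillation of $V$ on these sites. Suppose $\eta_x=1$, $\eta_y=0$. We reach $\eta^{xy}$ by the jumps $x\to z$, $z\to y$ if $\eta_z=0$, and by the jumps $z\to y$, $x\to z$ if $\eta_z=1$. The configuration from which $x\to z$ is made determines $\eta$, because the two cases differ at $y$. The same holds for $z\to y$, because they differ at $x$. Their $\nu$-weights are within a factor $e^\omega$ of $\nu(\eta)$. Minkowski's inequality gives
$$
D_{xy}\le e^{\omega}(D_{xz}+D_{zy}),
$$
which is trivial if two of the sites coincide. Now bisect $\gamma$ repeatedly. On the pieces of generation $k$ we have $\omega\lesssim(2^{-k}n/N)^\a$. This is summable, so the product of the factors $e^\omega$ is bounded. The second bound holds because, after erasing loops, the exchange of $x,y$ is a product of exchanges along $\gamma$ which uses each edge at most twice.

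(iii) Given $x,y,z$, define for any site $w$
$$
v_w=\big(\eta_we^{-V_{xw}/2},\,(1-\eta_w)e^{V_{xw}/2}\big)\in\R^2,
$$
and let $\kappa_w$ be the sum of the two components. Then $u_{ww'}=\det(v_w,v_{w'})$. Cramer's rule gives $\kappa_zu_{xy}=\kappa_yu_{xz}+\kappa_xu_{zy}$, that is,
\begin{equation}\label{three}
u_{xz}+u_{zy}-u_{xy}=(1-\kappa_y)u_{xz}+(1-\kappa_x)u_{zy}-(1-\kappa_z)u_{xy}.
\end{equation}
If two of the sites coincide, the left hand side is $0$. Otherwise each coefficient on the right is $O(\omega)$ and does not depend on the two occupation variables in the current which it multiplies.

The difference $\sum_{e\in\gamma}u_e-u_{xy}$ is the sum of the expressions \eqref{three} over all bisections. By \eqref{ibp2} and (ii), generation $k$ contributes at most $C(2^{-k}n/N)^\a\sum_{e\in\gamma}[h]_e$. Sum over $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}-{\rm(i)}]
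The entropy ${\rm Ent}(t)=E_\nu[f_t\log f_t]$ is nonnegative and ${\rm Ent}(0)\lesssim N^d$. We use $f\log(f'/f)\le f'-f-(\sqrt{f'}-\sqrt f)^2$ and \eqref{ibp}. By \eqref{A},
$$
p(y,y^i)e^{-V_e/2}-p(y^i,y)e^{V_e/2}=q_e/N+O(N^{-3\a}).
$$
Since $|E_fu_e|\lesssim D_e$, we obtain, for some $c_1\gtrsim1$ and with $f=f_t$,
\begin{equation}\label{ent}
\frac d{dt}{\rm Ent}\le-c_1N^d\D+N\Big|\sum_eq_eE_fu_e\Big|+CN^{2-3\a}\sum_eD_e.
\end{equation}

The constant $\bar q$ contributes $O(\sum_eD_e)$ to the middle sum. For $i<l$, let $\Gamma_n(y)$ be the sum of $E_fu_e$ along the oriented boundary of the square with corner $y$ and sides $n\be_i/N$, $n\be_l/N$. Put $I_n=n^{-2}\sum_yH_{il}(y)\Gamma_n(y)$. By summation by parts, $H$ contributes $N\sum_{i<l}I_1$.

Lemma \ref{lem:sew}-(iii) with $h=1$ gives
$$
\sum_y|\Gamma_n(y)|\lesssim(n/N)^\a\,n\sum_eD_e,\qquad n\le N.
$$
A square of side $2n$ consists of four squares of side $n$, so $\Gamma_{2n}(y)=\sum_a\Gamma_n(y+a)$ with four shifts $a$ of size $O(n/N)$. Therefore
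$$
|I_n-I_{2n}|=n^{-2}\Big|\sum_y\Big\{H_{il}(y)-\frac14\sum_aH_{il}(y-a)\Big\}\Gamma_n(y)\Big|\lesssim N^{-2\a}n^{2\a-1}\sum_eD_e.
$$
Also $|I_n|\lesssim N^{-1}\sum_eD_e$ for $N/2<n\le N$. Summing over dyadic $n$, we get $|I_1|\lesssim N^{-2\a}\sum_eD_e$.

Finally $\sum_eD_e\lesssim N^{d-1}\D^{1/2}$. So \eqref{ent} becomes
$$
N^{-d}\frac d{dt}{\rm Ent}\le-c_1\D+CN^{1-2\a}\D^{1/2}\le-\frac{c_1}2\D+CN^{2-4\a}.\qedhere
$$
\end{proof}

The next lemma is the microscopic form of the ansatz $\rho=P(V,\theta)$. For $r\ge4/N$, let $Q=Q_r(x)=\{y\in\Lambda_N:|y-x|_\infty\le3r\}$, and define the local value of the parameter by
$$
\vartheta_r(x)=\frac{\mathsf b}{\mathsf a+\mathsf b},\qquad\mathsf a=\frac1{|Q|}\sum_{z\in Q}e^{V(z)}(1-\eta_z),\qquad\mathsf b=\frac1{|Q|}\sum_{z\in Q}\eta_z.
$$
Write $P_y=P(V(y),\vartheta_r(x))$. A \emph{block error at scale $r$} is a field of the form
$$
Y(x)=\sum_yk_x(y)\{G_y(\eta_y,\eta_{y+a})-G_y(P_y,P_{y+a})\}.
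$$
Here $a\ne0$ is a lattice vector, and the weights are deterministic, satisfy $|k_x(y)|\lesssim(Nr)^{-d}$, and vanish unless $y,y+a\in Q$. The deterministic functions $G_y$ are affine in each variable and are $O(1)$ on $[0,1]^2$. Put $\De_r=r\D^{1/2}+(Nr)^{-d/2}$.

\begin{lem}\label{lem:block}
Let $Y$ be a block error at scale $r$, and let $h$ be scalar with $|\nabla_eh|\le\ell/N$. Then
\begin{align}
\Big|E_f\int hY\,dx\Big|&\lesssim\big(r\D^{1/2}+(Nr)^{-d}\big)\vn h+r\ell,\label{b1}\\
\vn Y&\lesssim\De_r.\label{b2}
\end{align}
Moreover, for $|a|_\infty\le r$,
\begin{equation}\label{b3}
\vn{\theta_r-\vartheta_r}+\vn{\vartheta_r(\cdot+a)-\vartheta_{2r}}\lesssim\De_r+N^{-\a}.
\end{equation}
\end{lem}

\begin{proof}
Since $P_y=e^{V(y)}\mathsf b/(\mathsf a+e^{V(y)}\mathsf b)$, we have the exact identity
\begin{equation}\label{exact}
\eta_y-P_y=\frac1{|Q|}\sum_{z\in Q}\frac{e^{(V(y)+V(z))/2}}{\mathsf a+e^{V(y)}\mathsf b}\,u_{yz}.
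\end{equation}
The coefficients are bounded. Like $\vartheta_r$, they change by $O(|Q|^{-1})$ under any exchange. The bracket in $Y$ equals
$$
\partial_1G_y(\eta_{y+a})\,(\eta_y-P_y)+\partial_2G_y(P_y)\,(\eta_{y+a}-P_{y+a}).
$$
Insert \eqref{exact} and apply \eqref{ibp2} to each term. The factor $g$ satisfies $\|\nabla g\|_\infty\lesssim|Q|^{-1}$ for the relevant exchange, except for the terms with $z=y+a$ in the first product. These have total weight $O(|Q|^{-1})$. Hence, for any $h$,
\begin{equation}\label{b4}
|E_f[hY(x)]|\lesssim|Q|^{-2}\sum_{y,z\in Q}[h]_{yz}+|Q|^{-1}\|h\|_f.
\end{equation}
By Lemma \ref{lem:sew}-(ii), $\sum_yD_{y,y+a}^2\lesssim|a|^2N^d\D$ for every lattice vector $a$. Therefore
$$
\int|Q_r(x)|^{-2}\sum_{y,z\in Q_r(x)}D_{yz}^2\,dx\lesssim r^2\D.
$$
For $h$ as in the statement, $\|\nabla_{yz}h\|_\infty\lesssim r\ell$ if $y,z\in Q$, and \eqref{b1} follows. For \eqref{b2}, take $h=Y(x)$ in \eqref{b4} and note that $\|\nabla_{yz}Y(x)\|_\infty\lesssim|Q|^{-1}$.

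Finally, let $r'\in\{r,2r\}$. We have $\sum_ym_r(x,y)P(V(y),c)=P_r(x,c)+O(N^{-\a})$. Hence
$$
P_r(x+a,\theta_r(x+a))-P_r(x+a,\vartheta_{r'}(x))=\psi_r*\eta(x+a)-P_r(x+a,\vartheta_{r'}(x))
$$
is a block error at scale $r'$ plus $O(N^{-\a})$. Since $P_r'\gtrsim1$, we get $\vn{\theta_r(\cdot+a)-\vartheta_{r'}}\lesssim\De_r+N^{-\a}$. This implies \eqref{b3}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}-{\rm(ii)}]
Call a field \emph{negligible} if it satisfies \eqref{negl} in place of $\cE$. This is the case if its norm $\vn{\cdot}$ is $\lesssim N^{-9/100}(1+\D^{1/2})$. Recall that $s\asymp N^{-1/5}$, so $s^\a\lesssim N^{-0.098}$. By \eqref{A},
$$
j_e=\sigma_eu_e+N^{-1}q_eg_e+O(N^{-3\a}),\qquad g_e=\tfrac12(\eta_y+\eta_{y^i})-\eta_y\eta_{y^i}.
$$
Accordingly $J=J^V+J^q+O(N^{1-3\a})$, where
$$
J^V_i=N\sum_em_s(x,e)\sigma_eu_e,\qquad J^q_i=\sum_em_s(x,e)q_eg_e.
$$
It suffices to show that $J^V+\nabla\psi_s*\eta-\nabla_xP_s(x,\theta_s)$ and $J^q-B_s(x,\theta_s)$ are negligible.

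\medskip\noindent{\it Step 1: the gradient part.}
Fix $i$. Since $\psi_s=U_s*\psi_{s/2}$, we can write $\psi_s(x)=s^{-1}\int_0^sk(x+t\be_i)dt$. Here $k$ is smooth, is supported in $[-s,s]^d$, and $|\nabla^jk|\lesssim s^{-d-j}$. Let $n=\lfloor Ns\rfloor$ and $a=n\be_i/N$. For $e=(y,y^i)$, Riemann sum approximation gives
$$
m_s(x,e)\sigma_e=\frac{N^{-d}}n\sum_{l=0}^{n-1}k(x-y+l\be_i/N)+O\big(N^{-\a}(Ns)^{-d}\big),
$$
where the error vanishes unless $e\subset Q_s(x)$. Thus the main part of $J_i^V$ is $\frac NnN^{-d}\sum_yk(x-y)\sum_eu_e$, the inner sum being over the segment from $y$ to $y+a$.

We replace the inner sum by $u_{y,y+a}$ using Lemma \ref{lem:sew}-(iii), and bound the error term by \eqref{ibp2}. Tested against $h_i$, the total cost is at most a constant times
$$
s^\a\int N(Ns)^{-d}\sum_{e\subset Q_s(x)}[h_i(x)]_e\,dx\lesssim s^\a\big(\D^{1/2}\vn h+\ell\big).
$$
Replacing $N/n$ by $s^{-1}$ costs a further $O(N^{-1}s^{-2})$. So, up to a negligible field,
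\begin{equation}\label{JV}
J_i^V(x)=s^{-1}N^{-d}\sum_yk(x-y)u_{y,y+a}.
\end{equation}

Next, $\partial_i\psi_s=s^{-1}\{k(\cdot+s\be_i)-k\}$. For any $\xi:\Lambda_N\to[0,1]$ this gives
\begin{equation}\label{grad}
\sum_y\partial_im_s(x,y)\xi_y=s^{-1}N^{-d}\sum_yk(x-y)(\xi_{y+a}-\xi_y)+O(N^{-1}s^{-2}).
\end{equation}
For $\xi=\eta$, the left hand side is $\partial_i\psi_s*\eta$. For $\xi_y=P(V(y),c)$, it is $\partial_{x_i}P_s(x,c)+O(N^{-\a}s^{-1})$.

The function $u_{y,y+a}+\eta_{y+a}-\eta_y$ is affine in each of $\eta_y,\eta_{y+a}$ and is $O(s^\a)$. Its value at $(P_y,P_{y+a})$ is $P_{y+a}-P_y$, because $u_{y,y+a}$ vanishes there. Combining \eqref{JV} and \eqref{grad}, we find that, up to a negligible field,
$$
J_i^V+\partial_i\psi_s*\eta=\partial_{x_i}P_s(x,\vartheta_s)+s^{\a-1}Y,
$$
with a block error $Y$ at scale $s$. By \eqref{b2}, \eqref{b3} and Lemma \ref{lem:coef}, dropping $Y$ and replacing $\vartheta_s$ by $\theta_s$ costs
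\begin{equation}\label{last}
s^{\a-1}(\De_s+N^{-\a})\lesssim s^\a\D^{1/2}+N^{-1/4}
\end{equation}
in the norm $\vn\cdot$. This is negligible.

\medskip\noindent{\it Step 2: the divergence free part.}
Let $r$ be dyadic with $N^{-3/5}\le r<2N^{-3/5}$. Define $J^{q,r}$ as $J^q$ with $m_r$ in place of $m_s$. By \eqref{semi},
$$
J^q=U*J^{q,r},\qquad U=U_s*U_{s/2}*\cdots*U_{2r}.
$$
Fix $c$ and put $F=\chi(P(\cdot,c))$. The value of $g_e$ at $(P(V(y),c),P(V(y^i),c))$ is $F(\bar V_e)+O(N^{-2\a})$. On the other hand, Lemma \ref{lem:rec}-(ii) gives
$$
B_i(\cdot,c)=\sum_ew_eq_e\{F(V^N)+F'(V^N)(\bar V_e-V^N)\}=\sum_ew_eq_eF(\bar V_e)+O(N^{1-3\a}).
$$
Therefore, with a block error $Y$ at scale $r$ in each component,
$$
J^{q,r}=\beta_r+q_*Y+O(N^{1-3\a}),\qquad\beta_r(x):=B_r(x,\vartheta_r(x)).
$$
The field $U*h$ satisfies the same bounds as $h$. Moreover $q_*r\lesssim N^{0.51-0.6}$, and $q_*(Nr)^{-d}\lesssim N^{-0.29}$ in every dimension. So $q_*U*Y$ is negligible by \eqref{b1}.

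It remains to compare $U*\beta_r$ with $\beta_s$. For dyadic $r'$ with $r\le r'<s$, \eqref{semi} gives
$$
(U_{2r'}*\beta_{r'}-\beta_{2r'})(x)=\int U_{2r'}(x-x')\{B_{r'}(x',\vartheta_{r'}(x'))-B_{r'}(x',\vartheta_{2r'}(x))\}dx'.
$$
By \eqref{b3}, its norm is $\lesssim\sup|\partial_cB_{r'}|\,(\De_{r'}+N^{-\a})$. The supremum is $O((r')^{\a-1})$, and it is $O(1)$ if $d=1$. Convolution with a probability density does not increase $\vn\cdot$, so we can sum over $r'$. For $d\ge2$ we get
$$
\vn{U*\beta_r-\beta_s}\lesssim s^\a\D^{1/2}+r^{\a-1}\{(Nr)^{-1}+N^{-\a}\}\lesssim s^\a\D^{1/2}+N^{-0.094}.
$$
For $d=1$ we get the bound $s\D^{1/2}+(Nr)^{-1/2}+N^{-\a}\log N$. Both are negligible. Finally, $\beta_s-B_s(x,\theta_s)$ is bounded as in \eqref{last}.
\end{proof}

\section{Convergence of the enhanced field}\label{sec:5}

We verify the assumptions of Theorem \ref{thm:main} for \eqref{layer}, with any $\a\in[\frac{49}{100},\frac12)$.

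Let $\mathbf X=(\mathbf X^k)_{k=1}^d$ be $\a$-H\"older rough paths on $\R$ with values in $\R^d$, with $1$-periodic increments and $X^k(0)=0$. Define $\hat b[\mathbf X]=(V,q,\V)$ by
\begin{gather*}
V(x)=\sum_kV^k(x_k),\qquad V^k(t)=X^k_k(t)-tX^k_k(1),\\
q_i(x)=X^i_i(1)+\sum_{k\ne i}\dot X^k_i(x_k),\qquad\V_i=Vq_i.
\end{gather*}
In $\V_i$, the product $V^l(x_l)\dot X_i^k(x_k)$ is a tensor product if $l\ne k$, and is the derivative of the rough integral $\int V^kdX^k_i$ if $l=k$. We have $\nabla\cdot q=0$ and $\nabla V+q=\sum_k\dot X^k(x_k)$.

After subtracting the value $V^l(x_l)$ at the base point $x$, each such product is the $k$-th derivative of a function which is $O(\la^{2\a})$ within distance $\la$ of $x$. This proves \eqref{enh}. It also shows that $\hat b[\mathbf X^n]\to\hat b[\mathbf X]$ whenever the rough paths converge locally uniformly with bounded $\a$-H\"older norms.

Let $\mathbf W$ be the Stratonovich lift of the $W^k$, extended from $[0,1]$ with periodic increments. The Stratonovich enhancement in Corollary \ref{cor} is $\hat b[\mathbf W]$.

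Set $X^k(t)=\sqrt N\int_0^t\zeta^k([N\tau])d\tau$, where $[\cdot]$ is the nearest integer. Let $\mathbf X_N$ be the canonical lift of these paths. Up to a shift by half a step, they are rescaled piecewise linear random walks. By \cite{BFH}, the lifts of such walks with bounded i.i.d.\ centered steps converge in law to Stratonovich Brownian motion, in the $\a$-H\"older rough path topology for every $\a<\frac12$. By Skorokhod's theorem we may assume that $\hat b[\mathbf X_N]\to\hat b[\mathbf W]$ almost surely, with bounded rough path norms.

\begin{lem}\label{lem:layer}
Almost surely, the rates \eqref{layer} satisfy {\rm(A)} for all large $N$ with one constant $M$, and $\hat b^N\to\hat b[\mathbf W]$.
\end{lem}

\begin{proof}
The constants here may depend on the realization. Let $V^k$ and $q$ be those of $\hat b[\mathbf X_N]$. On the lattice, take
$$
V(y)=\sum_k\Big\{V^k(y_k)+\frac{\zeta^k_k(Ny_k)^2}{8N}\Big\},\qquad q_e=q_i(y)\quad\text{for }e=(y,y^i).
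$$
Put $A=\zeta^i_i(Ny_i)/2\sqrt N$, $A'=\zeta_i^i(Ny_i+1)/2\sqrt N$ and $\sigma_e=\{(1+A)(1-A')\}^{1/2}$. Then
$$
V_e=A+A'+\tfrac12(A'^2-A^2)-\frac{X_i^i(1)}N=\log\frac{1+A}{1-A'}-\frac{X^i_i(1)}N+O(N^{-3/2}).
$$
The expressions for the rates in \eqref{A} follow, with errors $O(N^{-3/2})$. The expression for $q_e$ holds with
$$
\bar q=\sum_kX^k(1),\qquad H_{ik}(y)=Y^k_i(y_k)-Y^i_k(y_i),\qquad Y^k(t)=X^k\big(t+\tfrac1{2N}\big)-tX^k(1).
$$
The H\"older norms of $V$ and $H$ are bounded.

It remains to compare $\hat b^N$ with $\hat b[\mathbf X_N]$. We have $q^N=q$, $|q|\lesssim N^{1/2}$ and $|V^N-\sum_kV^k|\lesssim N^{-1/2}$. Since $q_i$ does not depend on $x_i$,
$$
\V_i^N-\V_i=\sum_l\epsilon_{il}(x_l)\,q_i(x),\qquad|\epsilon_{il}|\lesssim N^{-1/2}.
$$
This is a bounded function, so $\|\hat b^N\|$ is bounded.

We check that it tends to $0$ as a distribution. This is clear for the constant part of $q_i$. For $l\ne k$, the term $\epsilon_{il}(x_l)\dot X_i^k(x_k)$ is the $k$-th derivative of a function of size $O(N^{-1/2})$. For $l=k\ne i$, the function $V^k$ is affine on each cell, and $\epsilon_{ik}$ is its midpoint value minus $V^k$, up to $O(N^{-1})$. Since $\dot X_i^k$ is constant on cells, $\epsilon_{ik}\dot X_i^k$ is bounded and has cell averages $O(N^{-1/2})$. It therefore tends to $0$ weakly.
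\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first assertion follows from Lemma \ref{lem:layer} and Theorem \ref{thm:main}.

Let $\mathbf W^\varepsilon$ be the canonical lift of the $W^k$ convolved with a smooth, compactly supported probability density at scale $\varepsilon$. These lifts converge to $\mathbf W$ in probability in the $\a$-H\"older rough path topology, see Chapter 15 of \cite{FV}. That result is applied on short intervals, on which the periodic extension is a Brownian motion, and extended by Chen's relation. The field $\hat b[\mathbf W^\varepsilon]$ is smooth and satisfies $\V=Vq$, so \eqref{smooth} reduces to \eqref{pde}. Theorem \ref{thm:pde} gives the second assertion.

For $d=1$, apply Theorem 1.1 of \cite{FHSX} with $\varphi(v)=v$, with $\chi$ extended from $[0,1]$ to a function in $C_b^3$, and with a primitive of $\rho_0-\int\rho_0$ as initial value. It shows that the same classical solutions converge in probability, up to a positive random time, to the paracontrolled solution. The two limits therefore agree.
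\end{proof}

\end{document}
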